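\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}

\begin{document}

\title[Triple exponential bounds]
{Positive definite functions and triple exponential bounds
in the theorems of van der Waerden, Folkman and Rado}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that functions of several integer variables which are positive
definite in each variable can be made simultaneously almost constant on
large arithmetic cubes. This yields a short and efficient method for
the Ramsey theory of linear equations. We prove that the two-color
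van der Waerden number $W(k)$ is at most $\exp\exp\exp(O(k))$, two
exponentials below the bound of Gowers. We also obtain a triple
exponential bound in Folkman's theorem on finite sums, in place of
Taylor's tower, and a triple exponential bound in Rado's theorem for
every partition regular system.
\end{abstract}

\maketitle

\section*{Introduction}

Rado's theorem \cite{ra} describes the finite systems of homogeneous
linear equations that have a monochromatic solution in every finite
coloring of $\N$. It contains van der Waerden's theorem on arithmetic
progressions (see the survey \cite{br}) and the theorem of Folkman,
Rado and Sanders on finite sums. Ultrafilters give very short proofs of
results of this kind. For instance, Di Nasso \cite{dn} used iterated
hyper-extensions to find explicit ultrafilter witnesses for single
equations whose coefficients add up to zero, and suggested moving on to
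general systems. Such proofs do not tell how far one has to go to meet
the first monochromatic solution. This is one of the oldest questions
of the subject, and we address it here, by finitary methods, for all
partition regular systems. We write $[N]=\{1,\ldots,N\}$.

\medskip
\noindent
\textbf{Theorem.}
\emph{There is an absolute constant $C$ such that the following hold
for every $r\ge2$ and every $r$-coloring of $[N]$.}

\begin{enumerate}
\item
\emph{If $N\ge\exp\exp\big(C^k(\log r)^2\big)$, there is a monochromatic
arithmetic progression of length $k$.}

\item
\emph{If $N\ge\exp\exp\big((2^kr)^{Ck}\big)$, there are $k$ numbers
whose $2^k-1$ nonempty subset sums are distinct elements of $[N]$ of
the same color.}

\item
\emph{Consider a partition regular homogeneous linear system in $n$
unknowns, with integer coefficients of absolute value at most $H\ge1$. If
$$N\ \ge\ (2H)^{\exp((rn)^{Cn})},$$
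there is a monochromatic solution, in which $x_i\ne x_j$ unless the
system implies $x_i=x_j$.}
\end{enumerate}

\medskip
With two colors, (1) and (2) bound the van der Waerden number and the
Folkman number by
$$W(k)\ \le\ 2^{2^{2^{O(k)}}}\qquad\text{and}\qquad
F(k)\ \le\ 2^{2^{2^{O(k^2)}}}.$$
The first primitive recursive bound for $W(k)$ is due to Shelah
\cite{sh}. To our knowledge, the best bound in terms of $k$ has been
that of Gowers \cite{go1}, a tower of five twos with $k+9$ on top. For
$F(k)$, Taylor \cite{ta} gave a tower whose height is linear in $k$,
while a double exponential lower bound is proved in \cite{ben}.
Following work of Chapman and Prendiville \cite{cp}, Sanders \cite{sa1}
deduced from Gowers' results a bound $\exp\exp(r^{O(1)})$ for each
partition regular system, where the exponent depends on the system.
For single equations, better bounds in $r$ can be found in \cite{sa2}.

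Statement (1) comes from a density result (Theorem \ref{th-density}):
a subset of $[N]$ without $k$-term progressions has density
$O(\exp(-c^k\sqrt{\log\log N}))$, with $c>0$ absolute. For fixed $k$
this is the shape of the bound of Green and Tao \cite{gt} for $k=4$.
It may be compared with the bound $\exp(-(\log\log N)^{c_k})$ of Leng,
Sah and Sawhney \cite{lss}. Our concern, however, is the dependence
on $k$.

\smallskip
The main new tool is Theorem \ref{th-flat}, on functions that are
positive definite in each variable. Its proof follows the plan of
Gowers \cite{go1}, from whom we take the use of additive energy, the
covering of large frequencies by multilinear maps, and the interpolation
from sampled hyperplanes. Positive definiteness replaces his analysis
of arrangements, and lets us treat many functions at once at polynomial
cost. The idea of obtaining a large density increment from many
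frequencies at once goes back to Heath-Brown \cite{hb} and Szemer\'edi
\cite{sz}; it is combined with Schmidt's recurrence theorem \cite{sc}
in \cite{gt,lss}. The iteration over colors in Section \ref{sec-rado}
is modeled on \cite{cp,sa1}.

\smallskip
We assume elementary Fourier analysis and probability, and the minimax
theorem. From additive combinatorics we need only the
Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality,
both recalled in Section \ref{sec-positive}.

\bigskip
\section{Triangular families of linear forms}\label{sec-forms}

In this section we state two general results, to be proved in
Section \ref{sec-rado}, and we derive the Theorem from them.

All constants implied by the $O$-notation are absolute. We write $\E$
for averages, $e(t)=e^{2\pi it}$, $\Z_N=\Z/N\Z$, and $\|t\|$ for the
distance from $t$ to $\Z$. The \emph{density} of $A$ on a finite set
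$P$ is $|A\cap P|/|P|$.

\begin{definition}
Consider $n$ distinct linear forms with integer coefficients in the
variables $y_1,\ldots,y_m$. Let $\nu_l$ be the number of different
values, zero included, taken by the coefficient of $y_l$. The
\emph{complexity} of the family is
$$\kappa\ =\ \min\{n,\ \nu_1+\ldots+\nu_m\}.$$
A nonzero form is \emph{led} by the first variable that occurs in it.
The family is \emph{triangular} if its forms are nonzero, every variable
leads some form, and all the leading coefficients are equal to the same
$c>0$.
\end{definition}

Triangular families parametrize subsets of the $(m,p,c)$-sets of
Deuber \cite{de}. Notice that they satisfy $m\le n$.

\begin{theorem}\label{th-density}
There is an absolute constant $C$ such that, for $k\ge3$,
$0<\delta\le1/2$ and $N\ge\exp\exp\big(C^k\log^2(1/\delta)\big)$, every
subset of $[N]$ of density at least $\delta$ contains an arithmetic
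progression of length $k$.
\end{theorem}

\begin{theorem}\label{th-forms}
There is an absolute constant $C$ with the following property. Let
$\psi_1,\ldots,\psi_n$ be a triangular family in $m$ variables, of
complexity $\kappa$, with coefficients of absolute value at most $p$.
If $r\ge2$ and
$$N\ \ge\ (2p)^{\exp(C^\kappa(rn)^{Cm})},$$
then for every $r$-coloring of $[N]$ there is $y\in\Z^m$ such that
the numbers $\psi_i(y)$ are distinct elements of $[N]$ of the same color.
\end{theorem}

\begin{proof}[Proof of the Theorem]
For (1), apply Theorem \ref{th-density} to the largest color class.
For (2), the forms $\sum_{l\in S}y_l$ with $\emptyset\ne S\subseteq[k]$
make a triangular family with $m=k$, $n<2^k$, $p=1$ and $\kappa\le2k$.

For (3), Rado's columns condition \cite{ra} provides a partition
$[n]=I_1\sqcup\ldots\sqcup I_m$ into nonempty sets, and rational
solutions $v_1,\ldots,v_m$ of the system, such that $v_j$ equals $1$ on
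$I_j$ and $0$ on $I_{j+1}\cup\ldots\cup I_m$. By Cramer's rule they can
be chosen so that, for some $c\in\N$, all the vectors $cv_j$ are integral
with entries at most $(2nH)^{O(n^2)}$ in absolute value.

Again by Cramer's rule, the solution space has an integral basis with
entries bounded in the same way. A random combination of this basis with
coefficients in $[n^2]$ satisfies a given equality $x_i=x_j$ with
probability at most $n^{-2}$, unless the system implies it. So some such
combination $v$ satisfies only the implied equalities. Now
$$x\ =\ y_1\,cv_1+\ldots+y_m\,cv_m+y_{m+1}\,v$$
is a solution for every $y$. The distinct forms among its coordinates,
together with $cy_{m+1}$, make a triangular family of at most $n+1$
forms. Theorem \ref{th-forms} gives the result, after enlarging $C$.
\end{proof}

\bigskip
\section{Cubes, decompositions and polynomials}\label{sec-cubes}

A \emph{cube} of \emph{side} $L$ and \emph{step} $q\in\N$ is a set
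$Q=x+q[L]^n\subset\Z^n$. The \emph{coordinates} of its point $x+qu$ are
$u_1,\ldots,u_n$. For $n=1$ we speak of a progression of length $L$.
If $Q'\subseteq Q$ is a cube of side at least $2$, then each coordinate
of $Q$ is an affine function, with integer coefficients, of the
corresponding coordinate of $Q'$.

\begin{definition}
An $(\ell,\eps)$-\emph{decomposition} of a cube $Q$ is a family of
disjoint cubes of side $\ell$ contained in $Q$, the \emph{cells}, each
with a distinguished subset, its \emph{piece}, such that the pieces cover
all but at most $\eps|Q|$ points of $Q$. We call $\eps$ the \emph{loss}.
A property of pieces is \emph{obtained on $Q$ at cost $K$ and loss
$\eps$} if, for every integer $\ell\ge2$ such that $\ell^K$ is at most
the side of $Q$, there is an $(\ell,\eps)$-decomposition of $Q$ all of
whose pieces have the property.
\end{definition}

Costs are always taken to be integers. We shall use three operations.

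\begin{itemize}
\item
\emph{Cutting.} A cube of side $L$ and step $q$ can be cut into cells of
side $\ell$ and step $tq$, with loss at most $nt\ell/L$.

\item
\emph{Discarding} $\eps|Q|$ points from the pieces adds $\eps$ to the loss.

\item
\emph{Composing.} We can decompose $Q$ at cost $K_1$ into cells of side
$\ell^{K_2}$, decompose each cell at cost $K_2$, and intersect the new
pieces with the old ones. The costs multiply and the losses add.
\end{itemize}

A function \emph{varies by at most} $\eta$ on a set if any two of its
values there differ by at most $\eta$. The letter $M$ denotes an integer
$\ge2$. Since $\ell\ge2$, an extra factor $M^{O(1)}$ in the required side
is absorbed by a factor $M^{O(1)}$ in the cost.

\smallskip
The next two lemmas are Weyl's inequality and a form of Schmidt's theorem
\cite{sc}. We include proofs because we need the dependence on the degree.
The second one follows the lattice descent in the appendix of \cite{gt}.

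\begin{lemma}\label{lem-weyl}
Let $P$ be a real polynomial of degree at most $k$, where $k\ge1$, and
let $\theta$ be its coefficient of degree $k$. Let $I\subseteq[N]$ be an
interval, let $0<\delta\le1/2$, and put $\Delta=\delta^{-40^k}$. If
$|\sum_{x\in I}e(P(x))|\ge\delta N$, then $\|q\theta\|\le\Delta N^{-k}$
for some integer $1\le q\le\Delta$.
\end{lemma}

\begin{proof}
For $k=1$, sum the geometric series. Let $k\ge2$, and put
$\Delta_1=(8/\delta^2)^{40^{k-1}}$, so that $\Delta_1^8\le\Delta$. We may
assume $N^k>\Delta$. Then $N\ge2/\delta^2$ and $N^{k-1}\ge\Delta_1^4$.

Squaring the sum, we find at least $\delta^2N/8$ values $h\in[N]$ for
which the sum of $e(P(x+h)-P(x))$ over $I\cap(I-h)$ has modulus at least
$\delta^2N/8$. By induction and the pigeonhole principle, there is
$q_1\le\Delta_1$ such that $\beta=kq_1\theta$ satisfies
$$\|h\beta\|\le\eta\quad\text{for at least $\delta_1N$ values $h\in[N]$},$$
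where $\delta_1=\Delta_1^{-2}$ and $\eta=\Delta_1N^{1-k}\le\delta_1/8$.

We claim that $\|q_2\beta\|\le32\eta/(\delta_1^2N)$ for some
$1\le q_2\le2/\delta_1$. If $\delta_1N<2$, any of the above $h$ will do.
Otherwise two of them have a difference $q_2\le2/\delta_1$, and
$b=\|q_2\beta\|\le2\eta$. Suppose $b>0$. Along a residue class modulo
$q_2$, the numbers $h\beta$ lift to a real progression with difference
$\pm b$ and diameter at most $Nb/q_2$. This progression meets at most
$Nb/q_2+2$ of the intervals $[j-\eta,j+\eta]$ with $j\in\Z$, each in at
most $4\eta/b$ points. Hence $\delta_1N\le4\eta N+8\eta q_2/b$, which
gives the claim.

Finally, $q=kq_1q_2\le2k\Delta_1^3\le\Delta$ satisfies
$\|q\theta\|\le32\Delta_1^5N^{-k}\le\Delta N^{-k}$.
\end{proof}

\begin{lemma}\label{lem-schmidt}
Let $k,d\ge1$ and $L\ge2$ be integers, and let $\alpha\in\R^d$. There is
an integer $1\le q\le L^{O(40^kd^3)}$ such that $\|q^k\alpha_i\|\le1/L$
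for all $i$.
\end{lemma}

\begin{proof}
Put $B=2dL$, $Y=(2dB(4d+2))^d$ and $\Delta=(3Y)^{40^k}$. Call a full
lattice $\Lambda$ in a Euclidean space $E$ of dimension $j\le d$
\emph{admissible} if $\det\Lambda\le B^d(2d)^{d-j}$ and every point of $E$
is within distance $1$ of the dual lattice $\Lambda^*$. We show by
induction on $j$ that for every admissible $\Lambda$ and every
$\beta\in E$ there is $q\le\Delta^{2j}$ with
$$\dist(q^k\beta,\Lambda)\ \le\ \sqrt d+j.$$
The lemma is the case $\Lambda=B\Z^d$, $\beta=B\alpha$.

The case $j=0$ is trivial. Let $j\ge1$ and $N=\Delta^{2j}$, and suppose
that $\dist(x^k\beta,\Lambda)>\sqrt d$ for all $x\in[N]$. Fix a smooth,
even, real function $\psi$ supported in $(-1,1)$, with $\int\psi^2=1$ and
$\int(\psi')^2\le2\pi^2$. In orthonormal coordinates on $E$ put
$\Psi(t)=\prod_i\psi(t_i)$ and $\phi(t)=(d-|t|^2)\widehat\Psi(t)^2$. Then
$\phi(t)\le0$ for $|t|\ge\sqrt d$, and
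$$\widehat\phi\ =\ d\,\Psi*\Psi+\frac1{4\pi^2}\sum_i\partial_i\Psi*\partial_i\Psi.$$
So $\widehat\phi(0)\ge d/2$, $|\widehat\phi|\le3d/2$, and $\widehat\phi$
is supported in the ball $|\xi|\le2d$. This ball contains at most
$(4d+2)^d\det\Lambda\le Y$ points of $\Lambda^*$, since their Voronoi
cells lie in the ball of radius $2d+1$. By Poisson summation,
$$0\ \ge\ \det\Lambda\cdot\E_{x\in[N]}\sum_{\lambda\in\Lambda}\phi(x^k\beta-\lambda)
\ =\ \sum_{\xi\in\Lambda^*}\widehat\phi(\xi)\,\E_{x\in[N]}\,e(x^k\,\xi\cdot\beta).$$
Hence one of the averages with $0<|\xi|\le2d$ has modulus at least
$1/(3Y)$. Write this $\xi$ as $q_2\xi_0$, with $\xi_0$ primitive in
$\Lambda^*$. Counting the multiples of $\xi_0$ in the ball, we see that
$q_2\le Y$ and $|\xi_0|\ge1/Y$. Lemma \ref{lem-weyl} now gives
$q\le\Delta^2$ with $\|q\,\xi_0\cdot\beta\|\le\Delta N^{-k}$.

Since $\xi_0\cdot\Lambda=\Z$, there are $\lambda\in\Lambda$ and
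$\beta'\in\xi_0^\perp$ such that
$$|q^k\beta-\lambda-\beta'|\ \le\ Y\Delta q^{k-1}N^{-k}\ \le\ (\Delta^2/N)^k.$$
The lattice $\Lambda'=\Lambda\cap\xi_0^\perp$ has determinant
$|\xi_0|\det\Lambda$, and its dual is the orthogonal projection of
$\Lambda^*$. So it is admissible, and there is $q'\le N/\Delta^2$ with
$\dist((q')^k\beta',\Lambda')\le\sqrt d+j-1$. The integer $qq'$ is as
required.
\end{proof}

\begin{lemma}\label{lem-poly}
Let $k\ge1$ and $M\ge\max\{n,2^{k+1}\}$. Consider at most $M$ real
polynomials in the coordinates of a cube $Q\subset\Z^n$, each of degree
at most $k$ and involving at most $k$ coordinates. At cost $M^{O(k)}$ and
loss $1/M$ one obtains pieces on which each of them varies by at most
$1/M$ modulo $1$.
\end{lemma}

\begin{proof}
Suppose that the degrees are at most $j$, where $1\le j\le k$. Altogether
there are at most $4^kM\le M^3$ coefficients $\alpha$ of degree $j$. Given
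$\ell$, Lemma \ref{lem-schmidt} provides $t\le\ell^{M^{O(1)}}$ such that
$\|t^j\alpha\|\le(2kM4^k\ell^k)^{-1}$ for all of them. Cut $Q$ into cells
of side $\ell$, multiplying the step by $t$. This has cost $M^{O(1)}$ and
loss at most $1/(kM)$.

In the coordinates of a cell, the part of degree $j$ of each polynomial
is the old one multiplied by $t^j$, so its values are within $1/(2kM)$ of
integers. Delete that part and repeat. After $k$ repetitions only
constants remain.
\end{proof}

\bigskip
\section{Separately positive definite functions}\label{sec-positive}

Recall that a function $f$ on an abelian group is \emph{positive definite}
if all the finite matrices $(f(u_i-u_j))$ are positive semidefinite. On
$\Z$, these are the Fourier transforms of the finite positive measures on
$\R/\Z$.

\begin{definition}
Fix $k$ of the variables $w_1,\ldots,w_n$.

A function $f:\Z^n\to\C$ is $k$-\emph{positive} if $|f|\le1$, it depends
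only on these $k$ variables, and it is positive definite in each of them
when the other variables are fixed.

For $N$ prime, a $k$-\emph{spectrum} is a function
$\sigma:\Z^n\times\Z_N\to[0,1]$ with $\sum_\gamma\sigma(W,\gamma)\le1$ for
all $W$, which depends on $W$ only through these $k$ variables, and such
that for each of them the map $(w_j,\gamma)\mapsto\sigma(W,\gamma)$ is
positive definite on $\Z\times\Z_N$ when the other variables are fixed.
\end{definition}

In a family of such functions, the set of $k$ variables may change from
one member to another. We shall prove the following two statements
together, for suitable absolute constants $A,B\in\N$. In both of them
$M\ge\max\{n,2^{k+1}\}$, and $Q$ is a cube in $\Z^n$.

\begin{theorem}\label{th-flat}
Let $k\ge1$, and consider at most $M$ functions that are $k$-positive. At
cost $M^{B^{2k}}$ and loss $1/M$ one obtains on $Q$ pieces on which each
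of them varies by at most $1/M$.
\end{theorem}

\begin{theorem}\label{th-cover}
Let $k\ge0$, and consider at most $M$ $k$-spectra on $\Z^n\times\Z_N$,
where $N$ exceeds the side of $Q$. At cost $M^{B^{2k+1}}$ and loss $1/M$
one obtains on $Q$ pieces with the following property. For each of the
spectra $\sigma$ there is a list of at most $M^{A^k}$ polynomials over
$\Z_N$ in the coordinates of the cell, of degree at most $k$ and involving
only the $k$ variables of $\sigma$, such that for all $W$ in the piece
$$\sigma(W,\gamma)\ge1/M\ \Longrightarrow\
\gamma=P(W)\ \text{ for some $P$ in the list.}$$
\end{theorem}

We use two standard results about a finite subset $S$ of an abelian group
(see \cite{tv}). Let $E(S)$ be the number of solutions of
$u_1-u_2=u_3-u_4$ in $S$, let $K\ge2$, and write $aS$ for the $a$-fold
sumset.

\begin{itemize}
\item
(Balog--Szemer\'edi--Gowers.) \emph{If $E(S)\ge|S|^3/K$, there is
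$S'\subseteq S$ with $|S'|\ge K^{-O(1)}|S|$ and
$|S'-S'|\le K^{O(1)}|S'|$.}

\item
(Pl\"unnecke--Ruzsa.) \emph{If $|S-S|\le K|S|$, then
$|aS-bS|\le K^{a+b}|S|$.}
\end{itemize}

We also need the fact that a Freiman homomorphism of high order on a dense
subset of an interval is affine.

\begin{lemma}\label{lem-affine}
Let $N>\ell$ be prime, $0<\beta\le1$, and $s\ge40/\beta$. Let
$X\subseteq[\ell]\times\Z_N$ have at least $\max\{2,\beta\ell\}$ elements,
and assume that $sX-sX$ contains no point $(0,\gamma)$ with $\gamma\ne0$.
Then $X$ lies on the graph of a map $i\mapsto ai+b$ with $a,b\in\Z_N$.
\end{lemma}

\begin{proof}
The points of $X$ have distinct first coordinates. After translating and
subtracting an affine map, we may assume that these lie between $0$ and
$D<\ell$, and that $(0,0),(D,0)\in X$. Let $Y$ be the image of $X-X$ in
$\Z_D\times\Z_N$. It is symmetric, it contains $0$, and
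$|Y|\ge|X|-1\ge\beta\ell/2$.

Put $t=\lceil2/\beta\rceil$ and $j=6t+2$, so that $2j\le s$. A point
$(0,\gamma)\in jY$ lifts to a point $(aD,\gamma)\in jX-jX$ with $|a|\le j$.
Then $(0,\gamma)\in2jX-2jX$, and so $\gamma=0$. It follows that $(3t+1)Y$
projects injectively to $\Z_D$.

If $3tY\ne(3t+1)Y$, take $g_0=0$ and $g_i\in3iY\setminus(3i-1)Y$ for
$1\le i\le t$. The sets $g_i+Y$ are disjoint subsets of $(3t+1)Y$, of
total size greater than $\ell$, which is impossible. So $3tY$ is a
subgroup. Its order is at most $D<N$, hence its projection to $\Z_N$ is
trivial. Thus $X\subseteq\Z\times\{0\}$.
\end{proof}

For $k=0$, Theorem \ref{th-cover} is immediate: cut $Q$, and list the at
most $M$ values $\gamma$ with $\sigma\ge1/M$. Now let $k\ge1$. We
stress that the implied constants in the next two proofs do not depend on
$k$, $A$ or $B$.

\begin{proof}[Theorem \ref{th-cover} for $k-1$ implies Theorem \ref{th-flat} for $k$]
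Let $Q=x+q[L]^n$, and pick a prime $L<N\le2L$. Partition $\R/\Z$ into arcs
$I_\gamma$ of length $1/N$ centered at $\gamma/N$, for $\gamma\in\Z_N$. Put
$\eta=1/(24M^2)$ and $\delta=\eta^3/(16M^2)$.

\smallskip
\emph{The spectra.}
Consider one of the functions $f$ and one of its variables $w_j$. There
are at most $M^2$ such pairs. When the other variables are fixed, we have
$f=\int e(\theta w_j)\,d\mu(\theta)$ for a positive measure $\mu$ of mass
at most $1$. Let $\mu'$ be the image of $\mu$ under $\theta\mapsto q\theta$.
For $w_j=x_j+qi$ we then have $f=\int e(\theta i)\,d\nu(\theta)$, where
$\nu$ is a complex measure with $|\nu|\le\mu'$. Let
$$\Phi(t)\ =\ \big|\E_{z\in[N]}\,e(zt)\big|^2\ =\ \sum_zc_z\,e(zt),\qquad c_z\ge0,$$
and define
$$\sigma(W,\gamma)\ =\ \int\Phi(\gamma/N-\theta)\,d\mu'(\theta)
\ =\ \sum_zc_z\,e(z\gamma/N)\,f(W)\big|_{w_j=-qz}.$$
Since $\sum_\gamma\Phi(\gamma/N-\theta)=1$, the two expressions show that
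$\sigma$ is a $(k-1)$-spectrum, not involving $w_j$. Call the arc $I_\gamma$
\emph{heavy} if $\mu'(I_\gamma)\ge\delta$. As $\Phi(t)\ge1/3$ for
$|t|\le1/(2N)$, a heavy arc has $\sigma(W,\gamma)\ge\delta/3$.

\smallskip
\emph{The light arcs.}
Let $\nu_0$ be the restriction of $\nu$ to the other arcs. The Fej\'er
kernel $F(t)=\sum_{|i|\le2L}(1-\frac{|i|}{2L})e(it)$ satisfies
$0\le F(t)\le\min\{2L,1/(8L\|t\|^2)\}$. Summing over the arcs, we get
$\int F(\theta-\theta')\,d|\nu_0|(\theta')\le8\delta L$ for every $\theta$.
Therefore
$$\E_{i\in[L]}\Big|\int e(\theta i)\,d\nu_0\Big|^2
\ \le\ \frac2L\iint F(\theta-\theta')\,d|\nu_0|\,d|\nu_0|\ \le\ 16\delta.$$
Discard the points of $Q$ at which $|\int e(\theta i)\,d\nu_0|>\eta$ for
some pair $(f,w_j)$. The loss is at most $\eta$.

\smallskip
\emph{The heavy arcs.}
We compose three decompositions, each with loss at most $\eta$. First cut
$Q$ into cubes of step $q$ and side at most $\eta L$. In each of them apply
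Theorem \ref{th-cover} to all the above spectra, with a parameter
$M_1=M^{O(1)}$ that exceeds $3/\delta$. In each resulting cell, consider
all the polynomials $P(W)\,i/N$ modulo $1$, where $P$ is in the list of a
pair $(f,w_j)$ and $i$ is the $j$-th coordinate of $Q$. There are
$M^{O(A^{k-1})}$ of them, and each has degree at most $k$ in at most $k$
coordinates. By Lemma \ref{lem-poly}, make them all vary by at most $\eta$
modulo $1$. The total cost is
$$M^{O(B^{2k-1})+O(kA^{k-1})}\ \le\ M^{B^{2k}},$$
provided that $B\ge2A$ and $B$ is large enough.

Let $W,W'$ lie in the same final piece and differ only in their $j$-th
coordinates $i,i'$. They have the same heavy arcs, and each heavy arc
$I_\gamma$ has $\gamma=P(W)=P(W')$ for some $P$ in the list. So
$\|\gamma(i-i')/N\|\le\eta$. Since $|i-i'|\le\eta L$, we get
$\|\theta(i-i')\|\le3\eta/2$ for all $\theta\in I_\gamma$. Adding the light
arcs,
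$$|f(W)-f(W')|\ \le\ 3\pi\eta+2\eta\ \le\ 12\eta.$$

\smallskip
\emph{Joining the points.}
Consider a cell whose piece misses a proportion $\rho$ of it. Take
independent uniform points $W_0,W$ of the cell, and pass from $W_0$ to $W$
by changing the coordinates one at a time, in order. Each of the $n+1$
points on this path is uniformly distributed. So we can fix $W_0$ in such
a way that the path stays in the piece for all but a proportion $(n+1)\rho$
of the points $W$. Keep only the points $W$ for which it does. Now each $f$
varies by at most $24k\eta\le1/M$ on the piece, and the total loss is at
most $4(n+1)\eta\le1/M$.
\end{proof}

\begin{proof}[Theorem \ref{th-flat} for $k$ and Theorem \ref{th-cover} for $k-1$
imply Theorem \ref{th-cover} for $k$]
Let $L$ be the side of $Q$, and put $\eps=1/(10M^2)$. We describe the
construction for one spectrum $\sigma$. It is carried out for all of them
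in parallel: each of the two assumed theorems is applied in a single stage,
to the union of the families that the spectra produce.

Fix one of the variables $w_j$ of $\sigma$. A \emph{line} of a cube is a
set on which all the other variables are fixed. Call $\gamma$ an
\emph{atom} at $W$ if $\sigma(W,\gamma)\ge1/M$. There are at most $M$ atoms
at each point.

\smallskip
\emph{Step 1: additive structure on a line.}
Fix a line of $Q$, and regard $\sigma$ as a positive definite function of
$u=(w_j,\gamma)$. Let $S$ be any set of atoms $u$ over the line. By positive
definiteness and the Cauchy--Schwarz inequality,
$$\Big(\frac{|S|}M\Big)^2\ \le\ \Big(\sum_{u\in S}\sigma(u)\Big)^2
\ \le\ \sum_{u,v\in S}\sigma(u-v)\ \le\ E(S)^{1/2}(2L)^{1/2}.$$
Here we used that $u-v$ has fewer than $2L$ possible first coordinates, and
that $\sum_\gamma\sigma^2\le1$ for each of them. So
$E(S)\ge\eps|S|^3/(2M^4)$ whenever $|S|\ge\eps L$.

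Apply the Balog--Szemer\'edi--Gowers theorem repeatedly. All but $\eps L$
of the atoms over the line are partitioned into at most $K$ sets $S_a$ with
$|S_a-S_a|\le K|S_a|$, where $K=M^{O(1)}$. Discard the points that carry
one of the remaining atoms. Put
$$\beta=\frac\eps{2MK},\qquad s=\lceil40/\beta\rceil,\qquad
Z=\bigcup_a\{\gamma\mid(0,\gamma)\in sS_a-sS_a\}.$$
The set $S_a$ has at least $|S_a|/M$ different first coordinates, while
$|(s+1)S_a-sS_a|\le K^{2s+1}|S_a|$. Hence
$$|Z|\ \le\ MK^{2s+2}\ \le\ \exp(M^{O(1)}).$$

\smallskip
\emph{Step 2: a metric on the frequencies.}
Put $\eta=1/(8s)$ and $\tau=\eta^2/(10M)$. For $z_1,\ldots,z_m\in\Z_N$ define
$$\phi(\gamma)=\E_{b\in[m]}\cos(2\pi z_b\gamma/N),\qquad
|\gamma|_*=\sqrt{1-\phi(\gamma)}.$$
Since $2|\gamma|_*^2=\E_b|e(z_b\gamma/N)-1|^2$, the function $|\cdot|_*$ is
even and subadditive. Call a point $W\in Q$ \emph{good} if:

\begin{enumerate}
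\item[(i)]
$\sum_{\gamma'\ne\gamma}\sigma(W,\gamma')\,\phi(\gamma'-\gamma)^2\le\tau$
for every atom $\gamma$ at $W$;

\item[(ii)]
$\phi(\gamma)\le1/2$ for every $\gamma\ne0$ in the set $Z$ of the line
through $W$.
\end{enumerate}

Choose the $z_b$ independently and uniformly. For $\gamma\ne0$, the value
$\phi(\gamma)$ is an average of $m$ independent variables in $[-1,1]$ of
mean zero. By the inequalities of Markov and Hoeffding, a given point fails
to be good with probability at most $M/(m\tau)+|Z|e^{-m/8}$. This is at most
$\eps$ for a suitable $m=M^{O(1)}$. Fix the $z_b$ so that all but $\eps|Q|$
points are good, and discard the others.

The functions $f_z(W)=\sum_\gamma\sigma(W,\gamma)e(z\gamma/N)$ are
$k$-positive. Apply Theorem \ref{th-flat}, with a parameter $M_1=M^{O(1)}$,
to all the $f_z$ where $z$ is a sum of two or three of the $\pm z_b$. With
loss $\eps$ we obtain pieces on which they vary by at most $\tau$. The side
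$\ell_1$ of the cells will be specified in Step 4.

We claim that \emph{the atoms at the points of one piece fall into at most
$2M$ classes of $|\cdot|_*$-diameter at most $4\eta$}. Fix $W_0$ in the
piece, and let $\gamma$ be an atom at a point $W$ of the piece. For $p=2,3$,
the function
$$G_p(V)\ =\ \sum_{\gamma'}\sigma(V,\gamma')\,\phi(\gamma'-\gamma)^p$$
is an average of functions $e(-z\gamma/N)f_z(V)$ with $z$ as above. So
$|G_p(W)-G_p(W_0)|\le\tau$. We have $G_2(W)\ge1/M$, and
$G_2(W)-G_3(W)\le2\tau$ by (i). It follows that $G_2(W_0)\ge1/M-\tau$ and
$$\sum_{\gamma'}\sigma(W_0,\gamma')\,\phi(\gamma'-\gamma)^2\,|\gamma'-\gamma|_*^2
\ =\ G_2(W_0)-G_3(W_0)\ \le\ 4\tau.$$
Therefore
$$\sum_{|\gamma'-\gamma|_*\le\eta}\sigma(W_0,\gamma')
\ \ge\ \frac1M-\tau-\frac{4\tau}{\eta^2}\ \ge\ \frac1{2M}.$$
Thus a maximal family of atoms of the piece at mutual distances greater than
$2\eta$ has at most $2M$ members, and the claim follows.

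\smallskip
\emph{Step 3: the atoms are affine along lines.}
Fix a cell and one of its lines, with coordinate $i\in[\ell_1]$. It is
contained in a line of $Q$. Sort the atoms $(i,\gamma)$ at the points of
the piece on this line, according to their set $S_a$ and their class. This
gives at most $2MK$ sets $X\subseteq[\ell_1]\times\Z_N$.

If $(0,\gamma)\in sX-sX$, then $\gamma\in Z$ and
$|\gamma|_*\le4\eta s=1/2$. So $\phi(\gamma)\ge3/4$, and $\gamma=0$ by (ii).
Call $X$ \emph{large} if $|X|\ge\beta\ell_1$. We shall have
$\beta\ell_1\ge2$, so by Lemma \ref{lem-affine} every large $X$ lies on the
graph of an affine map. The other sets occupy at most $\eps\ell_1$ points
of the line, which we discard.

\smallskip
\emph{Step 4: interpolation.}
In each cell choose $t$ independent uniform pairs
$(i_b,i_b')\in[\ell_1]^2$. Given a large $X$, a pair consists of two
distinct first coordinates of $X$ with probability at least $\beta^2/2$.
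Take $t=M^{O(1)}$ with $2MKe^{-t\beta^2/2}\le\eps$. We can then fix the
pairs so that, on all but a proportion $\eps$ of the lines of the cell,
every large $X$ has such a pair. Discard the exceptional lines.

Let $\sigma'$ be the average of the $2t$ functions obtained from $\sigma$ by
freezing the $j$-th coordinate of the cell at one of the values $i_b,i_b'$.
It is a $(k-1)$-spectrum. Apply Theorem \ref{th-cover} to it on the cell,
with a parameter $M_2=M^{O(1)}$ that exceeds $2tM$ and $2/\beta$.
Accordingly, we set $\ell_1=\ell^{K_2}$, where $K_2$ is the cost of this
application and $\ell$ is the desired final side.

Let $\gamma$ be an atom at a point $W$ of a final piece, and let $i$ be the
$j$-th coordinate of $W$ in its cell of side $\ell_1$. Then $(i,\gamma)$
belongs to a large $X$ that also contains points $(i_b,\gamma_1)$ and
$(i_b',\gamma_2)$, for some $b$ with $i_b\ne i_b'$. Both
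$\sigma'(W,\gamma_1)$ and $\sigma'(W,\gamma_2)$ are at least $1/(2tM)$. So
$\gamma_1=P_1(W)$ and $\gamma_2=P_2(W)$ for some $P_1,P_2$ in the list of
$\sigma'$. As $X$ is affine,
$$\gamma\ =\ P_1(W)+\frac{i-i_b}{i_b'-i_b}\,\big(P_2(W)-P_1(W)\big),$$
where the division takes place in $\Z_N$. The right side is a polynomial of
degree at most $k$ in the variables of $\sigma$. The number of choices for
$(b,P_1,P_2)$ is at most $tM_2^{2A^{k-1}}\le M^{A^k}$ if $A$ is large
enough. The total cost is $M^{O(B^{2k})}\le M^{B^{2k+1}}$ if $B$ is large
enough. There were four discards for each spectrum and two decompositions,
so the loss is at most $4M\eps+2\eps\le1/M$.
\end{proof}

By induction, Theorems \ref{th-flat} and \ref{th-cover} hold for all $k$.

\bigskip
\section{Dual functions and convolutions}\label{sec-dual}

We now pass to the functions of one variable that appear when one counts
solutions of linear equations.

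\begin{definition}
A \emph{dual function} of \emph{order} $k\ge1$ and \emph{side} $L$ is a
function on $\Z$ of the form
$$D(x)\ =\ \E_{W\in[L]^k}\prod_{\omega\in\{0,1\}^k\setminus\{0\}}
u_\omega(x+\omega\cdot W),\qquad u_\omega:\Z\to[-1,1].$$
\end{definition}

The link with the previous section is the following observation.

\begin{lemma}\label{lem-mixed}
Let $v_\omega:\Z\to[-1,1]$ for $\omega\in\{0,1\}^k$. There is a
$k$-positive function $F$ on $\Z^k$ such that for all $W\in[L]^k$
$$\E_{y\in[L]}\prod_\omega v_\omega(y+\omega\cdot W)
\ =\ 2^k(k+1)\,F(3w_1+1,\ldots,3w_k+1).$$
\end{lemma}

\begin{proof}
We may assume that $v_0$ vanishes outside $[L]$, and that the other
$v_\omega$ vanish outside $[(k+1)L]$. Define $U$ on $\Z\times\Z_3^k$ by
$U(3y+\sum_i\omega_i,\,\omega)=v_\omega(y)$ for $\omega\in\{0,1\}^k$, and
$U=0$ elsewhere. Let $a_i=(1,e_i)$, where $e_i$ is the $i$-th unit vector,
and put
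$$F(W)\ =\ \frac1{2^k(k+1)L}\sum_{x\in\Z\times\Z_3^k}\
\prod_\omega U\Big(x+\sum_i\omega_iw_ia_i\Big).$$
Then $|F|\le1$. In each variable $F$ is an autocorrelation, so it is
positive definite. When all $w_i\equiv1$ modulo $3$, only the points
$x=(3y,0)$ contribute, and the identity follows.
\end{proof}

\begin{theorem}\label{th-dual}
There is an absolute constant $C_1$ with the following property. Let
$M\ge2^{k+1}$, $K=M^{C_1^k}$ and $\ell\ge2$. Consider at most $M$ dual
functions of order $k$ and side $L\ge\ell^K$. Then every interval $I$ of
length at least $\ell^K$ has an $(\ell,1/M)$-decomposition on whose pieces
each of them varies by at most $1/M$.
\end{theorem}

\begin{proof}
A dual function of order $1$ varies by at most $2\ell/L$ on an interval of
length $\ell$, so for $k=1$ it is enough to cut $I$. Assume the result for
order $k$, and let the functions $D_a$ have order $k+1$.

Put $\eta=1/(1000M^3)$, $m=\eta^{-2}$ and $n=km$. Let $K_1$ be the cost
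given by the inductive hypothesis with parameter $Mm$, and let $K_2$ be the
cost in Theorem \ref{th-flat} with parameter $M^2m$. Put
$$\ell_1=\ell^{K_1},\qquad\ell_2=\ell_1^{K_2},\qquad\ell_3=n\ell_2/\eta.$$
If $C_1$ is large enough, our assumption gives $L,|I|\ge\ell_3/\eta$. Cut
$I$ into intervals of length $\ell_3$, with loss $\eta$. Let $I'$ be one of
them, and fix $x_0\in I'$.

In the product defining $D_a(x)$, let $G_a(x,W)$ be the product of the
factors with $\omega_{k+1}=0$, where now $W\in[L]^k$. The average over
$w_{k+1}$ of the product of the other factors changes by at most $2\eta$
when $x\in I'$ is replaced by $x_0$. Call $\Lambda_a(W)$ its value at $x_0$.
Thus
$$\big|D_a(x)-\E_{W\in[L]^k}\,\Lambda_a(W)\,G_a(x,W)\big|\ \le\ 2\eta
\qquad(x\in I').$$
For $\mathbf W=(W_1,\ldots,W_m)\in[L]^n$ put
$$\operatorname{err}(\mathbf W)\ =\ \sum_a\E_{x\in I'}
\big|D_a(x)-\E_{b\in[m]}\,\Lambda_a(W_b)\,G_a(x,W_b)\big|.$$
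By the variance bound for independent samples, the mean of
$\operatorname{err}$ on $[L]^n$ is at most $M(2\eta+m^{-1/2})=3M\eta$.

Each $\Lambda_a$ has the form considered in Lemma \ref{lem-mixed}. Cut
$[L]^n$ into cubes of step $1$ and side $\ell_2$, and apply Theorem
\ref{th-flat} on their images under the map $w\mapsto3w+1$ in every
variable. This gives an $(\ell_1,2\eta)$-decomposition of $[L]^n$ on whose
pieces all the functions $\mathbf W\mapsto\Lambda_a(W_b)$ vary by at most
$\eta$. By averaging, there is a cell on which $\operatorname{err}$ has mean
at most $10M\eta$, and whose piece misses at most a proportion $10\eta$ of
it.

This cell is a product $Q_1\times\ldots\times Q_m$ of $k$-dimensional cubes
of side $\ell_1$ \emph{with the same step} $q$, and $q\ell_1\le2\ell_2$. Let
$\lambda_{ab}$ be a value of $\Lambda_a(W_b)$ on the piece, and put
$$D_{ab}(x)\ =\ \lambda_{ab}\,\E_{W\in Q_b}\,G_a(x,W).$$
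Averaging over the cell, we get
$$\E_{x\in I'}\sum_a\big|D_a(x)-\E_b\,D_{ab}(x)\big|
\ \le\ 10M\eta+M(\eta+20\eta)\ =\ 31M\eta.$$
Discard the points $x$ where the sum over $a$ exceeds $1/(4M)$. The loss is
at most $124M^2\eta$.

For every $x_1$, the function $i\mapsto D_{ab}(x_1+qi)$ is a dual function
of order $k$ and side $\ell_1$. Cut $I'$ into progressions of step $q$ and
length $\ell_1$, with loss $2\eta$. On each of them apply the inductive
hypothesis to all the $D_{ab}$. On the resulting pieces, each $D_a$ varies
by at most $\eta+1/(2M)\le1/M$. The total loss is at most
$4\eta+124M^2\eta\le1/M$.
\end{proof}

A \emph{convolution of order} $s$ on $\Z_N$, where $N$ need not be prime, is
a convex combination of functions of the form
$$x\ \longmapsto\ \E_{u_1+\ldots+u_s=x}\ \prod_{t=1}^sF_t(u_1,\ldots,u_s),$$
where $F_t:\Z_N^s\to[-1,1]$ does not depend on $u_t$. We regard functions on
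$\Z_N$ as periodic functions on $\Z$.

\begin{theorem}\label{th-conv}
Let $D$ be a convolution of order $s$ on $\Z_N$, and let $I\subseteq[N]$ be
an interval with $|I|\ge N/M$. At cost $M^{2^{O(s)}}$ and loss $1/M$ one
obtains on $I$ pieces on which $D$ varies by at most $1/M$.
\end{theorem}

\begin{proof}
We use duality, as in \cite{go2}. For $g:\Z_N\to[-1,1]$, let $\mathcal Dg$
be the dual function of order $s$ and side $N$ with all $u_\omega=g$. The
Cauchy--Schwarz inequality, applied once for each $u_t$ in order to remove
$F_t$, gives
$$\big|\E_{\Z_N}\,gD\big|^{2^s}\ \le\
\E_{x\in\Z_N,\,W\in\Z_N^s}\prod_{\omega\in\{0,1\}^s}g(x+\omega\cdot W)
\ =\ \E_{\Z_N}\,g\,\mathcal Dg.$$
Put $\eps=1/(100M^3)$ and $R=\eps^{1-2^s}$. Since $t\le\eps+Rt^{2^s}$ for all
real $t$, we have $\E\,g\,(D-R\,\mathcal Dg)\le\eps$ for every $g$. By the
minimax theorem, there is a convex combination $\Phi$ of functions
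$\mathcal Dg$ such that $\E\,g\,(D-R\Phi)\le\eps$ for every $g$. This means
that $\E|D-R\Phi|\le\eps$.

By independent sampling, there is an average $\Phi'$ of $(R/\eps)^2$ dual
functions with $\E|D-R\Phi'|\le2\eps$. Discard the points of $I$ where
$|D-R\Phi'|>1/(4M)$. The loss is at most $8M^2\eps$. Now apply Theorem
\ref{th-dual} to these dual functions, with parameter
$(R/\eps)^2=M^{O(2^s)}$.
\end{proof}

\bigskip
\section{Arithmetic progressions and Rado's theorem}\label{sec-rado}

Both theorems of Section \ref{sec-forms} rest on one counting result: a set
whose density cannot be increased by a factor of about $1+1/(16n^2)$ contains
many copies of a given configuration of $n$ points.

\begin{proposition}\label{prop-count}
There is an absolute constant $C_2$ with the following property. Let
$\lambda_1,\ldots,\lambda_n$ be distinct linear forms in $m\ge1$ variables,
of complexity at most $\kappa$, with integer coefficients of absolute value
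at most $p$, where $p\ge1$. Let $0<\eta\le1/4$, $0<\alpha\le1$, $\ell\ge2p$
and $K=\lceil\eta^{-C_2^\kappa}\rceil$.

Let $Q\subseteq[-R,R]^m$ be a cube of side at least $\ell^K$, let
$b:Q\to[0,1]$ have mean $\beta$, and let $T$ be an interval with
$mpR\le\eta|T|$. Assume that $A\subseteq\Z$ has

\begin{enumerate}
\item[(a)]
density at most $\alpha$ on every progression of length $\ell$ and step at
most $R$, and

\item[(b)]
density at least $(1-\frac1{16n^2})\alpha$ on $T$.
\end{enumerate}

Then
$$\E_{x\in T,\,y\in Q}\ b(y)\prod_{i=1}^n1_A(x+\lambda_i(y))
\ \ge\ \tfrac34\,\alpha^n\beta-O(n^2\sqrt\eta).$$
\end{proposition}

\begin{proof}
Let $t_j$ be the above average with the product restricted to $i\le j$, so
that $t_0=\beta$. Fix $j\ge1$, put $\mu_i=\lambda_i-\lambda_j$ for $i<j$, and
define
$$D(x)\ =\ \E_{y\in Q}\ b(y)\prod_{i<j}1_A(x+\mu_i(y)).$$
Since $|\lambda_j(y)|\le\eta|T|$, a shift of $x$ gives
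$$t_j=\E_T\,1_AD+O(\eta),\qquad t_{j-1}=\E_T\,D+O(\eta).$$

\smallskip
\emph{The function $D$ is locally a convolution.}
For each $i<j$ choose a variable that occurs in $\mu_i$, and record it
together with its coefficient. This produces at most $\kappa$ different pairs
$(y_{l_t},d_t)$, which we index by $1\le t<s$. So $s\le\kappa+1$ and
$d=\prod_t|d_t|\le\ell^s$. Let $Q$ have step $q$ and side $L$, and put
$v_t=-(qd/d_t)e_{l_t}$.

Let $L_1=\ell^{K_1}$, where $K_1$ is the cost in Theorem \ref{th-conv} for
order $s$ and $M=\lceil s^s/\eta\rceil$. If $C_2$ is large enough, then
$sdL_1\le\eta L$. As $qL\le4R$, it follows that $qdL_1\le R$. So we can cut
$T$ into progressions $x_0+qd[L_1]$, with loss $\eta$.

Extend $b$ by zero outside $Q$. For $u_1,\ldots,u_{s-1}\in[L_1]$, replacing
$y$ with $y+\sum_{t<s}u_tv_t$ changes the average defining $D$ by $O(\eta)$.
Make this replacement, and also put $x=x_0+qd(u_1+\ldots+u_s)$. Then the
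factor $b$ does not depend on $u_s$. If $t$ is the index recorded for $i$,
the $i$-th factor does not depend on $u_t$, because $qd+\mu_i(v_t)=0$.

Now fix $u=u_1+\ldots+u_s\in[L_1]$, and average over
$u_1,\ldots,u_{s-1}\in[L_1]$. The variable $u_s$ stays in the interval
$(-(s-1)L_1,L_1]$, so we can work modulo $sL_1$. The conditions
$u_t\in[L_1]$ for $t<s$ can be included in the factor that does not depend
on $u_s$. We conclude that
$$D(x_0+qdu)\ =\ s^{s-1}D'(u)+O(\eta)\qquad(u\in[L_1]),$$
where $D'$ is a convolution of order $s$ on $\Z_{sL_1}$. By Theorem
\ref{th-conv}, $T$ has an $(\ell,O(\eta))$-decomposition on whose pieces $D$
varies by $O(\eta)$. Its cells have step at most $qdL_1\le R$.

\smallskip
\emph{An upper bound.}
Let $a(x)$ be the density of $A$ on the cell containing $x$, and let
$a(x)=\alpha$ outside the cells. Then $0\le a\le\alpha$ by (a), and
$\E_T\,1_AD=\E_T\,aD+O(\eta)$. Hence
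$$(*)\qquad\alpha t_{j-1}-t_j\ =\ \E_T\,(\alpha-a)D+O(\eta).$$
In particular $t_j\le\alpha t_{j-1}+O(\eta)$ for every $j$, and so
$t_n\le\alpha^n\beta+O(n\eta)$. This bound did not use (b).

We apply the same argument to the $2(j-1)$ forms $\mu_i(y),\mu_i(y')$ with
$i<j$, on the cube $Q\times Q$ and with the weight $b(y)b(y')$. These forms
are distinct, because the $\mu_i$ are distinct and nonzero. They have
complexity at most $2\kappa$, coefficients bounded by $2p$, and values
bounded by $2\eta|T|$. So only the constants change, and we obtain
$$\E_T\,D^2\ \le\ \alpha^{2j-2}\beta^2+O(n\eta).$$

\smallskip
\emph{The lower bound.}
By (b) we have
$$\E_T(\alpha-a)^2\ \le\ \alpha\,\E_T(\alpha-a)\ \le\ \frac{\alpha^2}{16n^2}+O(\eta).$$
So $(*)$ and the Cauchy--Schwarz inequality give
$$\alpha t_{j-1}-t_j\ \le\ \frac{\alpha^j\beta}{4n}+O(\sqrt{n\eta}).$$
Multiply by $\alpha^{n-j}$ and sum over $j$.
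\end{proof}

\begin{proof}[Proof of Theorem \ref{th-density}]
Suppose that $A\subseteq[N]$ has density at least $\delta$ and contains no
$k$-term progression. We use Proposition \ref{prop-count} with $m=1$,
$\lambda_i(y)=iy$ for $i\in[k]$, $b=1$ and $p=\kappa=k$. Put
$\eps=1/(16k^2)$. Choose $\eta=\delta^{O(k)}$ so that the error term is less
than $\frac34(\delta/2)^k$, and let $K$ be as in the proposition. Then
$\log K\le2^{O(k)}\log(1/\delta)$.

Let $\ell\ge2k$, and assume that $A$ has density $\delta'\ge\delta/2$ on a
progression of length $\ell^{2K}$. Rescale this progression to
$T=[\ell^{2K}]$, and take $R=\ell^K$ and $Q=[R]$. Let $\alpha$ be the largest
density of the rescaled set on a progression of length $\ell$ and step at most
$R$. Then $\alpha\ge\delta'$. The average in the proposition vanishes, so (b)
fails. Thus $A$ has density $\alpha>\delta'/(1-\eps)$ on a progression of
length $\ell$.

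This step cannot be performed $J=\lceil\eps^{-1}\log(2/\delta)\rceil$ times
in succession. But if $N\ge L_0=(2k)^{(2K)^J}$, then $A$ has density at least
$\delta/2$ on some interval of length $L_0$, and it can. So $N<L_0$, and
$$\log\log L_0\ =\ O(J\log K)\ \le\ 2^{O(k)}\log^2(1/\delta).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-forms}]
Let $n_j$ be the number of forms led by one of the last $j$ variables. These
forms involve only those variables. Put
$$\eps=\frac1{16n^2},\qquad\rho=\frac1{2^mr},\qquad\beta_j=2^{-j}\rho^{n_j},\qquad
J=r\Big\lceil2+\frac4\eps\log\frac1\rho\Big\rceil.$$
Then $J\le(rn)^{O(1)}$. Choose $\eta\le\eps\rho/(4J)$ so small that the error
term in Proposition \ref{prop-count}, plus $2\eta$, is at most $\beta_m/2$.
This is possible with $\log(1/\eta)\le(rn)^{O(1)}$. The corresponding $K$
satisfies $\log K\le2^{O(\kappa)}(rn)^{O(1)}$. Define $K_1=2$ and
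$K_{j+1}=2(K^2K_j)^J$. We prove the following by induction on $j\le m$.

\smallskip
\begin{itemize}
\item
\emph{Let $\ell\ge2p$ and $N\ge\ell^{K_j}$. For every $r$-coloring of $[N]$
there is a color class with two properties. First, for at least a proportion
$\beta_j$ of the points of some cube of side $\ell$ in $[-2N,2N]^j$, it
contains the values of all the $n_j$ forms. Second, it has density at least
$2^{-j}/r$ on some progression of length $\ell$ and step at most $N$.}
\end{itemize}

\smallskip
For $j=1$ the only form is $cy_m$, and we take the most frequent color on
$c[\ell]$.

Assume the statement for some $j<m$. Write the forms led by $y_{m-j}$ as
$x+\lambda_i(y)$, where $x=cy_{m-j}$ and $y$ denotes the last $j$ variables.
Let $A_1,\ldots,A_r$ be the intersections of the color classes with $c\Z$.
For a progression $P$, let $\delta_h(P)$ be the largest density of $A_h$ on a
translate of $P$. Put $K'=K^2K_j$. Starting from
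$P=c[\ell^{(K')^J}]\subseteq[N]$, we perform at most $J$ rounds of the
following procedure.

\smallskip
\emph{One round.}
Let the current progression be $P=q[L]\subseteq[N]$, where $c$ divides $q$,
$L=\ell_1^{K'}$, and $\ell_1$ is a power of $\ell$. Put $N'=\ell_1^{KK_j}$ and
$R=2N'$. By the choice of $K'$,
$$mpR\ell_1\ \le\ \eta L.$$
Give each $u\in[N']$ the color of $qu$, and apply the inductive hypothesis with
$\ell_1^K$ in place of $\ell$. We get a color $h$ and a cube
$Q\subseteq[-R,R]^j$ of side $\ell_1^K$. Let $b$ be the indicator function of
the points of $Q$ at which all the $n_j$ forms have color $h$ in this coloring.
Its mean is at least $\beta_j$. Let
$$\alpha\ =\ \max_{1\le t\le R}\delta_h(qt[\ell_1]).$$
The second part of the inductive hypothesis gives $\alpha\ge2^{-j}/r\ge\rho$.
If $\delta_h(P)\ge(1-\eps)\alpha$, the round is \emph{successful}. Otherwise we
replace $P$ with a progression $qt[\ell_1]$ that attains the maximum, and begin
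a new round.

\smallskip
\emph{Some round is successful.}
A translate of $P$ can be cut into translates of $qt[\ell_1]$ with loss at most
$\eta$. So a replacement decreases each of $\delta_1,\ldots,\delta_r$ by at most
$\eta$. In a failed round of color $h$, the value $\delta_h$ is multiplied by at
least $1+\eps$, and becomes at least $\rho$. Before the next failed round of the
same color, it decreases by at most $J\eta\le\eps\rho/4$. So the values of
$\delta_h$ right after the successive failed rounds of color $h$ increase by
factors of at least $1+\eps/2$. There are therefore at most
$1+4\eps^{-1}\log(1/\rho)$ failed rounds of each color, and fewer than $J$ in all.

\smallskip
\emph{A successful round.}
Let $T$ be a translate of $P$ on which $A_h$ has density $\delta_h(P)$. Since $T$
meets $A_h$, it is contained in $c\Z\cap[-2N,2N]$. Rescale $T$ to an interval and
apply Proposition \ref{prop-count}, with $\ell_1$ in place of $\ell$. It shows that
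all the $n_{j+1}$ forms have color $h$ on at least a proportion
$$\tfrac34\,\rho^{\,n_{j+1}-n_j}\beta_j-O(n^2\sqrt\eta)\ \ge\ \beta_{j+1}+2\eta$$
of the points of $(T/c)\times qQ\subseteq[-2N,2N]^{j+1}$.

Cut this product into cubes of side $\ell$ whose step is that of $qQ$. The side of
$Q$ is a multiple of $\ell$, so the loss is at most $2cR\ell/L\le2\eta$. On one of
these cubes the proportion is at least $\beta_{j+1}$. Moreover, $A_h$ has density at
least $(1-\eps)\alpha\ge2^{-j-1}/r$ on $T$, and hence on some $\ell$ consecutive
terms of $T$. This completes the induction.

\smallskip
Finally, take $j=m$, and let $\ell$ be the least power of $2p$ greater than
$n^2/\beta_m$. Two distinct forms agree on at most a proportion $1/\ell$ of a cube
of side $\ell$. So at some point all the forms have the same color and take distinct
values. Since $\log K_m\le(4J)^m\log K$ and $\log(1/\beta_m)\le(rn)^{O(1)}$, the
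requirement $N\ge\ell^{K_m}$ follows from the hypothesis when $C$ is large enough.
\end{proof}

\bigskip
\section{Final remarks}

In the proof of Theorem \ref{th-density}, the number of density increments is only
polynomial in $k$. The third exponential comes from the cost of a single increment:
the parameter $M$ is raised to a fixed power at each level of the inductions in
Sections \ref{sec-positive} and \ref{sec-dual}. A version of Theorem \ref{th-conv}
with cost $M^{s^{O(1)}}$ would give a double exponential bound for $W(k)$.

For Folkman's theorem, the upper bound and the lower bound of \cite{ben} are now one
exponential apart, and we do not know which has the right height. It would also be
interesting to find analogues of our results for the finite unions theorem and for
the Hales--Jewett theorem. Our method does not apply to them, because it relies on
Fourier analysis and on interpolation along arithmetic progressions.

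\end{document}
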